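# One-way ballistic transport for all times along curved, disordered domain walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-dimensional Dirac operators with a domain wall of index ν along an arbitrary chord-arc curve, with independent random impurities of arbitrary strength. Almost surely, the absolutely continuous spectrum in the bulk gap has multiplicity exactly |ν|. If ν ≠ 0, the gap contains no singular spectrum, and every state in the gap moves ballistically along the wall in the direction given by the sign of ν. For |ν| = 1 we determine the motion: the time needed to reach a point is asymptotically 2π times the mean density of states of the arc travelled. We assume no small parameter, no asymptotic straightness and no ergodicity.

## 1. Results

### 1.1 The model

On $L^2(\mathbb R^2;\mathbb C^2\otimes\mathbb C^N)$, with domain $H^1$, consider
$$H=\sigma_1D_1+\sigma_2D_2+Q(x),\qquad D=-i\nabla .$$
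Fix constants $K\ge1$, $q$, $r_0$, $0<\Delta\le M$, and two diagonal $N\times N$ matrices $S_\pm$ with diagonal entries in $\{1,-1\}$.

A **wall** is a pair $(\Phi,Q)$. Here $\Phi=(s,r)$ is an orientation-preserving $K$-bi-Lipschitz homeomorphism of $\mathbb R^2$ with $\Phi(0)=0$. The matrix $Q$ is measurable and Hermitian, $|Q|\le q$, and
$$|Q(x)-M\sigma_3\otimes S_\pm|\le M-\Delta\qquad\text{a.e. on }\{\pm r>r_0\}.\tag{1}$$
The bulk gap and the index are
$$\mathcal G=(-\Delta,\Delta),\qquad \nu=\tfrac12\operatorname{tr}(S_--S_+).$$

The coordinate $s$ runs along the interface $\{r=0\}$. Every unbounded chord-arc curve is such an interface [Tu], so infinitely many corners are allowed. In the strip $|r|\le r_0$ the bounded coefficient $Q$ is arbitrary. The operator $\varepsilon\sigma\cdot D+\kappa\sigma_3$ of [Ba1] equals $\varepsilon H$ with $N=1$ and $Q=\kappa\sigma_3/\varepsilon$. It is covered for every $\varepsilon>0$, with $|\nu|=1$, whenever $\kappa$ is bounded and $\pm\kappa\ge c>0$ on $\{\pm r>r_0\}$.

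Let $B$ be any open disc centred at $0$, and put $x_j=\Phi^{-1}(j,0)$. We add impurities:
$$H_\omega=\sigma\cdot D+Q_\omega,\qquad Q_\omega(x)=Q(x)+\sum_{j\in\mathbb Z}\sum_{k\ge1}\omega_{jk}\,u_k(x-x_j).$$
We assume the following.

* **(D1)** The $\omega_{jk}$ are independent, and $\omega_{jk}$ has an absolutely continuous law $\mu_k$ on $[-1,1]$.
* **(D2)** The $u_k$ are Hermitian, vanish outside $B$, and $\sum\|u_k\|_\infty<\infty$. At each point of $B$, $u_1$ is a positive multiple of the identity.
* **(D3)** If a matrix-valued $v\in L^1(B)$ satisfies $\int\operatorname{tr}(u_kv)=0$ for all $k$, then $v=0$. For $N=1$ we only require that the diagonal of $v$ vanish.

For $N=1$ one may take suitably scaled products of a smooth bump, a monomial, and $1$ or $\sigma_3$. This is a random electric potential together with a random change of the wall profile. The impurities may be smooth and arbitrarily weak, or arbitrarily strong. Each $(\Phi,Q_\omega)$ is again a wall, with larger $q$ and $r_0$.

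### 1.2 The theorems

Write $P_A$ for spectral projections and $\psi_t=e^{-itH_\omega}\psi$.

**Theorem 1.** *For every wall, the following hold almost surely.*

*(a) The absolutely continuous spectrum of $H_\omega$ has multiplicity exactly $|\nu|$ at almost every $E\in\mathcal G$.*

*(b) If $\nu\ne0$, then $H_\omega$ has no singular spectrum in $\mathcal G$. Its part in $\mathcal G$ is therefore unitarily equivalent to multiplication by $E$ on $L^2(\mathcal G;\mathbb C^{|\nu|})$.*

*(c) If $\nu\neq0$, every $\psi\in\operatorname{Ran}P_{\mathcal G}$ stays near the wall and moves ballistically in one direction:*
$$\lim_{L\to\infty}\sup_t\|1_{\{|r|>L\}}\psi_t\|=0,\qquad \lim_{v\downarrow0}\ \limsup_{t\to+\infty}\|1_{\{\operatorname{sgn}(\nu)s\le vt\}}\psi_t\|=0 .$$

Replacing $\Phi$ by $-\Phi$ changes the signs of $s$ and $\nu$, so we may assume $\nu\ge0$.

Now let $\nu=1$. Put $\chi_j=1_{\{j\le s<j+1\}}$ and define $\rho_j$ by
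$$\int_A\rho_j(E,\omega)\,dE=2\pi\operatorname{Tr}(P_A\chi_jP_A),\qquad A\Subset\mathcal G .$$
We will see that $1/K\le\mathbb E\rho_j<\infty$ a.e. Define the deterministic function
$$\mathcal T(a,E)=\int_0^a\mathbb E\rho_{\lfloor a'\rfloor}(E)\,da',$$
and let $\ell(\cdot,E)$ be the inverse of $\mathcal T(\cdot,E)$.

**Theorem 2 (time of flight).** *Let $\nu=1$. Almost surely, for all $\psi\in\operatorname{Ran}P_{\mathcal G}$ and all bounded Lipschitz $\varphi$,*
$$\langle\psi_t,\varphi(s/t)\psi_t\rangle-\langle\psi,\varphi\big(\ell(t,H_\omega)/t\big)\psi\rangle\longrightarrow0\qquad(t\to+\infty).$$

**Example.** For a straight wall $Q=\kappa(x_2)\sigma_3$, Theorem 2 gives the asymptotic speed $v(E)=1/\mathbb E\rho_0(E)$. Let $\lambda_i$ be the positive eigenvalues of $\sigma_2D_2+\kappa\sigma_3$. The clean wall has one linear branch and the dispersive branches $\pm(\xi^2+\lambda_i^2)^{1/2}$. By Lemma 8, as the impurities are scaled to zero,
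$$\frac1{v(E)}\rightharpoonup1+2\sum_{\lambda_i<|E|}\frac{|E|}{\sqrt{E^2-\lambda_i^2}}$$
as measures on $\mathcal G$. So the dispersive modes slow the chiral mode down even at arbitrarily weak disorder.

The example also shows that disorder is necessary in Theorem 1. For $\lambda_1<|E|<\Delta$, the clean wall has multiplicity at least three and carries waves in both directions.

### 1.3 Previous results

* **Semiclassical wavepackets.** Propagation along curved walls was established in [BBD+, Dr1, Ba1]; see also [Va, FV]. These results concern finite times. Those of [Ba1] hold for $t\ll\varepsilon^{-1/2}$, before scattering couples the branches, and exclude turning points.
* **Scattering theory.** Chen and Bal [CB] treat decaying perturbations of a straight wall. Drouot [Dr2] constructs reflectionless generalized eigenfunctions for a wall with two straight ends, at most energies below the first dispersive threshold.
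* **Index methods.** For lattice models, the gap is contained in the absolutely continuous spectrum, for straight edges [BW] and curved edges [DSZ]. Becker and Yang [BY] treat half-planes, allow a mobility gap, and show that the multiplicity is *at least* $|\nu|$. These methods give no upper bound on the multiplicity. As noted in [DSZ], they do not exclude other spectral types.
* **Mourre estimates.** These give purely absolutely continuous edge spectrum for Landau Hamiltonians with weak disorder [DP, FGW].
* **Reduced models.** Analogues of (a) and (b) are known for ergodic systems of ordinary differential equations with finitely many channels [SS, LSS]. Bal [Ba2] showed, in a diffusion approximation for finitely many modes, that only the protected modes transmit.

To my knowledge, Theorems 1 and 2 are the first results that determine the spectral type, the exact multiplicity and the long-time motion of all gap states for a two-dimensional interface with non-decaying curvature and disorder of arbitrary strength.

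The results have limits. We need a true bulk gap, and (D3) uses infinitely many random parameters per impurity. We obtain no rates of convergence, and we prove Theorem 2 only for $|\nu|=1$.

### 1.4 The method

The influence of a distant impurity on the Green function tends to zero in probability, simply by measurability. This influence is the product of an outgoing and an incoming wave. Hence each end of the wall carries only one kind of wave, which gives (a). The argument is related to Kotani's principle that absolutely continuous spectrum forces determinism [Ko], and it uses limits at infinity as in [LS].

For (b) we follow the idea of Jakšić and Last [JL] that singular spectrum avoids the support of the absolutely continuous spectrum. Their rank-one argument is replaced by a Fermi golden rule argument, in the spirit of [AHS].

For the dynamics we combine a residence-time bound like Guarneri's [Gu] with a bound on the total backflow through a cross-section. Compactness of the space of walls replaces ergodicity.

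## 2. Deterministic tools

In this section $H$ is the operator of any wall, and $I\subset\mathcal G$ is a compact interval. Estimates are uniform over walls with given constants. Inner products are antilinear in the first slot, and $\|\cdot\|_1$, $\|\cdot\|_2$ are the trace and Hilbert–Schmidt norms. Set
$$\Lambda_j=\min(1,\max(0,s-j)),\qquad J_j=i[H,\Lambda_j]=\chi_j\,\sigma\cdot\nabla s,\qquad w_j=\frac{\langle r\rangle}{\langle s-j\rangle}.$$
Then $|J_j|\le K\chi_j$ and $\chi_j\le\sqrt2\,w_j$.

### 2.1 Localization

For real $g\in C_c^\infty(\mathcal G)$, define $\mathcal E_H(x)f=(g(H)f)(x)$.

**Lemma 3.** *Let $H,H'$ have arbitrary Hermitian coefficients $Q,Q'$, bounded by a fixed constant.*

*(i) The map $x\mapsto\mathcal E_H(x)$ is uniformly bounded and uniformly $\frac12$-Hölder.*

*(ii) If $Q=Q'$ on $B(x,L)$, then $\|\mathcal E_H(x)-\mathcal E_{H'}(x)\|=O(L^{-\infty})$.*

*(iii) If one of the two inequalities in (1) holds throughout $B(x,L)$, then $\|\mathcal E_H(x)\|=O(L^{-\infty})$.*

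*Proof.* Suppose $\phi,H\phi,H^2\phi$ are locally in $L^2$. Then $\phi$ and $H\phi$ are locally in $H^1\subset L^4$, so $\sigma\cdot D\phi\in L^4_{loc}$ and $\phi\in W^{1,4}_{loc}$. Thus
$$\|\phi\|_{C^{1/2}(B(x,1))}\le C\sum_{i=0}^2\|H^i\phi\|_{L^2(B(x,3))}.$$
This gives (i).

For (ii), finite propagation speed gives $1_{B(x,3)}(e^{itH}-e^{itH'})=0$ for $|t|<L-3$. By Fourier inversion, $1_{B(x,3)}(H^ig(H)-H'^ig(H'))=O(L^{-\infty})$. Apply the estimate above to $\phi=(g(H)-g(H'))f$.

For (iii), let $Q'=Q$ on $B(x,L)$ and $Q'=M\sigma_3\otimes S_\pm$ elsewhere. Then $\|H'\phi\|\ge\Delta\|\phi\|$, so $g(H')=0$ and (ii) applies. ∎

The same comparison on the sets $\{\pm r>L\}$ gives $\|1_{\{|r|>L\}}g(H)\|=O(L^{-\infty})$. By density, this proves the first claim of Theorem 1(c).

Part (iii) gives $\|\mathcal E_H(x)\|=O(\langle r(x)\rangle^{-\infty})$. Integrating in $x$, we obtain
$$\sup_j\|w_jP_I\|_2\le C_I.\tag{2}$$
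In particular $P_I\chi_jP_I$ and $P_IJ_jP_I$ are bounded in trace norm, uniformly in $j$. By Cauchy–Schwarz, the vector measure $A\mapsto w_jP_Af$ has total variation at most $C_I\|f\|$ on $I$.

### 2.2 The quantized current

The next formula is known in many settings. We prove it for our rough walls.

**Lemma 4.** *For Borel $A\Subset\mathcal G$, $\ \operatorname{Tr}(P_AJ_0P_A)=\nu|A|/2\pi$.*

*Proof.* Both sides are measures in $A$. It suffices to show that $\operatorname{Tr}(g(H)J_0g(H))$ equals $c:=\frac\nu{2\pi}\int g^2$.

*Stream function.* Let $Y(x)=\operatorname{Tr}(\mathcal E_H(x)^*\sigma\,\mathcal E_H(x))$, a continuous real vector field. For $\theta\in C_c^\infty$, the operator $g(H)\theta g(H)$ is trace class and $H$ is bounded on its range. Hence
$$\int\nabla\theta\cdot Y=\operatorname{Tr}\,i[H,g(H)\theta g(H)]=0 .$$
So $Y=(\partial_2\mathcal M,-\partial_1\mathcal M)$ with $\mathcal M\in C^1$. Since $Y$ decays rapidly in $r$, the limits $\mathcal M_\pm=\lim_{r\to\pm\infty}\mathcal M(\Phi^{-1}(s,r))$ exist and do not depend on $s$. Changing variables,
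$$\operatorname{Tr}(g(H)J_0g(H))=\int\chi_0\,ds\wedge d\mathcal M=\mathcal M_+-\mathcal M_- .$$

*The sharp straight wall.* Let $Q=M\sigma_3\otimes S_\pm$ for $\pm x_2>0$. The $N$ components decouple, and those with equal signs on both sides have no spectrum in $\mathcal G$.

For the mass $m=\mp M\operatorname{sgn}x_2$, we have $H^2=D_1^2+(\sigma_2D_2+m\sigma_3)^2$. The only spectrum of the transverse operator in $(-M,M)$ is the simple eigenvalue $0$. Its eigenfunction is $e^{-M|x_2|}(1,\pm1)^T$, on which $\sigma_1=\pm1$ and $H=\pm D_1$. This component contributes $\pm\frac1{2\pi}\int g^2$.

Summing, the jump $\mathcal M_+-\mathcal M_-$ equals $c$. By Euclidean covariance this holds for every sharp straight wall.

*The general wall.* Let $\gamma(r)=\Phi^{-1}(0,r)$ and let $L$ be large. As $r$ decreases from $0$, let $z$ be the first point of $\gamma$ with $|z|=L$. Rotate so that $z=(L,0)$. Put $\Pi=[-3L,L]\times[-2L,2L]$ and $d=L/(4K^2)$. On $B(z,2d)$ we have $r\le-L/(2K)$. Define
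$$Q'=\begin{cases}M\sigma_3\otimes S_+&\text{outside }\Pi,\\ M\sigma_3\otimes S_-&\text{on }\Pi\cap B(z,2d),\\ Q&\text{elsewhere.}\end{cases}$$
The corresponding field $Y'$ is also divergence free; let $\mathcal M'$ be its stream function.

Let $z_-$ be the first point of $\gamma$, going from $0$ to $z$, at distance $d$ from $z$. The arc from $0$ to $z_-$ lies in $\{|x|\le L\}\setminus B(z,d)$, so its distance from $\partial\Pi$ is at least $d^2/(2L)$. Let $z_+$ be the mirror image of $z_-$ in the line $x_1=L$. We follow $\mathcal M'$ around a loop of length $O(L)$.

1. Go straight from $z_-$ to $z_+$. On $B(z,2d)$, $Q'$ is a sharp straight wall. By Lemma 3(ii), the increment is $c+o(1)$.
2. Go horizontally to the circle $|x|=5L$, and along it to a point $\gamma(r_+)$ with $r_+>0$. This path stays at distance $\gtrsim L$ from $\Pi$. By Lemma 3(iii), the increment is $o(1)$.
3. Return along $\gamma$ to $z_-$. Here $Y'-Y=O(L^{-\infty})$. This follows from Lemma 3(ii) where $|x|\le L/4$, and from Lemma 3(iii), applied to both operators, elsewhere. The increment is $\mathcal M_--\mathcal M_++o(1)$.

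The increments sum to zero. Let $L\to\infty$. ∎

### 2.3 Unique continuation

Call $Q$ **massive** if $\int_{B'}\operatorname{tr}(\sigma_3Q)\ne0$ for every disc $B'\subset B$ with rational centre and radius.

**Lemma 5.** *In (i) and (ii), $Q$ is any bounded Hermitian coefficient.*

*(i) An $L^2_{loc}$ solution of $(H-E)\phi=0$ on a connected open set is continuous. If it vanishes on a nonempty open subset, it vanishes identically.*

*(ii) If $Q$ is massive and $\phi,\psi\in L^2(B)$ are nonzero solutions on $B$ with the same $E$, then $\langle\phi,u_k\psi\rangle\ne0$ for some $k$.*

*(iii) For a wall, if $A\subset I$ is Borel and $1_BP_A=0$, then $P_A=0$.*

*Proof.* (i) This is Carleman's theorem, and we recall the argument. As in Lemma 3, $\phi=(\phi_1,\phi_2)\in W^{1,4}_{loc}$. The vector $v=(\phi_1,\overline{\phi_2})$ satisfies $|\bar\partial v|\le C|v|$, so $\bar\partial v=Av$ with $A$ bounded. On a small disc, $X=1+\bar\partial^{-1}(AX)$ has an invertible solution by contraction. Then $X^{-1}v$ is holomorphic, and the claim follows.

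(ii) Suppose all the pairings vanish. By (i), there is a nonempty open set on which some scalar component $\psi_a$ and some scalar component $\phi_b$ have no zeros. For $N>1$, (D3) gives $\psi\phi^*=0$, a contradiction.

For $N=1$, (D3) gives $\overline{\phi_1}\psi_1=\overline{\phi_2}\psi_2=0$. So $a\ne b$, and $\psi_b=\phi_a=0$ on that open set. The $a$-th equation for $\psi$ and the $b$-th equation for $\phi$ then give $Q_{11}=Q_{22}=E$ there. This contradicts massiveness.

(iii) Let $f\in\operatorname{Ran}P_A$. The measure $m=w_0P_{\bullet}f$ has finite variation, so $dm=w_0\phi_E\,d|m|(E)$ for some $\phi_E\in L^2_{loc}$. Testing against a countable dense family of test functions shows that, for $|m|$-a.e. $E$, $(H-E)\phi_E=0$ and $\phi_E=0$ on $B$. By (i), $m=0$, so $f=0$. ∎

### 2.4 Boundary values of the resolvent

We use the Hilbert-space form of the theorems of Privalov and Kolmogorov ([As]; [St, Ch. II, §5]):

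> Let $m$ be a measure on $\mathbb R$ with values in a separable Hilbert space and finite total variation $\|m\|$. Then $\int(\lambda-z)^{-1}dm(\lambda)$ has norm limits at $z=E\pm i0$ for a.e. $E$. Their difference is $2\pi i\,dm_{ac}/dE$. Each limit exceeds $a$ in norm on a set of measure at most $C\|m\|/a$.

Let $R(z)=(H-z)^{-1}$ and $B_j=x_j+B$.

**Lemma 6.** *Let $f\in L^2$ have compact support. For a.e. $E\in I$, the limits*
$$\psi_f^\pm=R(E\pm i0)f,\qquad F_j=1_{B_j}R(E+i0)1_{B_j}$$
*exist, the first in the norm $\|w_0\cdot\|$ and the second in operator norm. Uniformly in $j$,*
$$\big|\{E\in I:\ \|w_j\psi_f^\pm\|+\|F_j\|>a\}\big|\le C_f/a.\tag{3}$$

*Proof.* Take $0\le g\in C_c^\infty(\mathcal G)$ equal to $1$ near $I$. Write $R(z)=g(H)R(z)+h_z(H)$, where $h_z(\lambda)=(1-g(\lambda))/(\lambda-z)$.

For the first term, apply the quoted theorem to $w_jP_\bullet g(H)f$ and to the Hilbert–Schmidt-valued measure $1_{B_j}P_\bullet g(H)1_{B_j}$. By (2), their variations are bounded uniformly in $j$.

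For the second term, $\|[\langle r\rangle,e^{itH}]\|\le K|t|$ gives $\|[\langle r\rangle,h(H)]\|\le C\|h'\|_{H^1}$. So $h_z(H)$ and $\langle r\rangle h_z(H)f$ are bounded and norm continuous for $z$ near $I$. Finally, $w_j\le\langle r\rangle$. ∎

Diagonalize the absolutely continuous part of $H$ in $I$ as $\int_I^\oplus\mathfrak h(E)\,dE$. Write $\hat f(E)$ for the component of $P_IP_{ac}f$. By (2), the operator $w_0P_IP_{ac}$ has a Hilbert–Schmidt kernel $w_0Z(E)$:
$$P_IP_{ac}f=\int_IZ(E)\hat f(E)\,dE,\qquad\int_I\|w_0Z(E)\|_2^2\,dE<\infty .$$
The jump formula gives, for a.e. $E$,
$$\psi_f^+-\psi_f^-=2\pi i\,Z\hat f,\qquad\operatorname{Im}\langle f,\psi_f^\pm\rangle=\pm\pi\|\hat f(E)\|^2,\qquad\operatorname{Im}F_0=\pi1_BZZ^*1_B.\tag{4}$$
In particular $Z\hat f$ solves $(H-E)\phi=0$. Fix a countable dense $\mathbb Q[i]$-linear space $\mathcal F$ of compactly supported $L^2$ functions. Then $\{\hat f(E):f\in\mathcal F\}$ is dense in $\mathfrak h(E)$ for a.e. $E$.

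Put $J_j(E)=Z(E)^*J_jZ(E)$. Apply Lemma 4 after removing from $A$ a null set that carries the singular spectrum. This gives
$$\operatorname{tr}J_0(E)=\nu/2\pi\quad\text{for a.e. }E\in I.\tag{5}$$

Finally, let $(H-E)\phi=f$ with $w_0\phi\in L^2$. If $\Lambda_{j'}-\Lambda_j=1$ on the support of $f$, integration by parts gives
$$\langle\phi,J_j\phi\rangle-\langle\phi,J_{j'}\phi\rangle=2\operatorname{Im}\langle f,\phi\rangle.\tag{6}$$
This is justified because $\phi$ times a compactly supported Lipschitz function of $s$ lies in $H^1$. Taking $f=0$ shows that $J_j(E)$ does not depend on $j$.

## 3. Exact multiplicity

We now work with $H_\omega$, and equip the pairs $(E,\omega)$ with the probability $\mathbf P=|I|^{-1}dE\otimes\mathbb P$. The objects in Lemma 6 are jointly measurable, as a.e. limits of continuous functions. By (3), the sequences $\|w_j\psi_f^\pm\|$ and $\|F_j\|$ are tight.

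For a rational disc $B'\subset B$, put
$$\xi_{j,B'}=\int_{B'}\operatorname{tr}\big(\sigma_3Q_\omega(x_j+x)\big)\,dx .$$
By (D2) and (D3), $\int_{B'}\operatorname{tr}(\sigma_3u_k)\ne0$ for some $k\ge2$. So $\xi_{j,B'}$ is a fixed nonzero multiple of $\omega_{jk}$ plus a variable independent of $\omega_{jk}$. Since $\mu_k$ has no atoms, the sequence $1/|\xi_{j,B'}|$ is tight as well.

**Lemma 7.** *For $f,f'\in\mathcal F$ and $k\ge1$,*
$$X_j:=\langle\psi_{f'}^-,\,u_k(\cdot-x_j)\,\psi_f^+\rangle\to0\quad\text{in probability as }|j|\to\infty .$$

*Proof.* Let $h(E,\omega)=\langle f',\psi_f^+\rangle$. Replace the single coordinate $\omega_{jk}$ by an independent copy $\omega_{jk}+\tau$, and mark the resulting objects with a tilde.

The function $h$ is a limit in probability of functions of $E$ and finitely many coordinates. For large $|j|$ the replacement does not change such a function, and it always preserves the law. Hence
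$$\tilde h-h\to0\quad\text{in probability as }|j|\to\infty.\tag{7}$$

Write $u=u_k(\cdot-x_j)$. Passing to boundary values in the resolvent identities gives
$$\tilde h-h=-\tau X_j+\tau^2\langle u\psi_{f'}^-,\tilde F_j\,u\psi_f^+\rangle,\qquad\tilde F_j=F_j-\tau F_ju\tilde F_j .$$
Fix $\eta,a>0$. Let $\Xi_j$ be the event that $|X_j|\ge\eta$ and that $\|F_j\|$, $\|1_{B_j}\psi_f^+\|$ and $\|1_{B_j}\psi_{f'}^-\|$ are all at most $a$. This event depends only on $(E,\omega)$. There is $\delta>0$, independent of $j$, such that on $\Xi_j\cap\{|\tau|\le\delta\}$ we have $\|\tilde F_j\|\le2a$ and
$$|\tilde h-h|\ge\eta|\tau|/2 .$$

By compactness, $c_\delta=\inf_{y\in\operatorname{supp}\mu_k}\mu_k([y-\delta,y+\delta])$ is positive. For every $\delta'>0$,
$$c_\delta\,\mathbf P(\Xi_j)\le\mathbf P(\Xi_j,\ |\tau|\le\delta)\le\mathbf P(|\tau|\le\delta')+\mathbf P(|\tilde h-h|\ge\eta\delta'/2).$$
Let $|j|\to\infty$ and use (7), then let $\delta'\to0$. We get $\mathbf P(\Xi_j)\to0$. Since $a$ is arbitrary, tightness finishes the proof. ∎

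**Proof of Theorem 1(a).**

*Step 1: a good sequence.* Choose a deterministic sequence $j\to+\infty$ along which all the countably many quantities in Lemma 7 tend to $0$ a.e.

List the tight sequences $\|w_j\psi_f^\pm\|$ and $1/|\xi_{j,B'}|$ as $V_j^{(i)}$, $i\ge1$. Given $\eta>0$, choose $a_i$ with $\sup_j\mathbf P(V_j^{(i)}>a_i)\le2^{-i}\eta$. For each $j$, the event that $V_j^{(i)}\le a_i$ for all $i$ has probability at least $1-\eta$. So, with probability at least $1-\eta$, it occurs infinitely often along our sequence.

As $\eta$ is arbitrary, for a.e. $(E,\omega)$ there is a subsequence along which every $V^{(i)}_j$ is bounded. Fix such a pair $(E,\omega)$.

*Step 2: each end carries one kind of wave.* The translates $\psi_f^\pm(x_j+\cdot)$ are bounded in $L^2_{loc}$. On any fixed disc they eventually solve the homogeneous equation, so they are bounded in $H^1_{loc}$.

Along a further subsequence, they converge in $L^2_{loc}$ to limits $\Psi_f^\pm$, and $Q_\omega(x_j+\cdot)$ converges weak-* to some $Q_\infty$. The coefficient $Q_\infty$ is massive, because each $1/|\xi_{j,B'}|$ stays bounded. Moreover,
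$$(\sigma\cdot D+Q_\infty-E)\Psi_f^\pm=0\ \text{ on }\mathbb R^2,\qquad\langle\Psi_{f'}^-,u_k\Psi_f^+\rangle=0\ \text{ for all }f,f',k.$$
By Lemma 5(i) and (ii), either all the $\Psi_f^+$ vanish or all the $\Psi_f^-$ vanish.

For any $\psi$ we have $\|\chi_j1_{\{|r|>L\}}\psi\|\le\sqrt2\|w_j\psi\|/L$. Hence there is a sign $\epsilon$ such that, along the subsequence and for every $f\in\mathcal F$,
$$\|\chi_j\psi_f^{-\epsilon}\|\to0,\qquad\|\chi_j\psi_f^{\epsilon}\|=O(1).$$
In the same way, there are a sign $\epsilon'$ and a sequence $j'\to-\infty$ with $\|\chi_{j'}\psi_f^{-\epsilon'}\|\to0$ for every $f$.

*Step 3: conservation of current.* If $\epsilon=\epsilon'$, apply (6) and (4) to $\psi_f^{-\epsilon}$. This gives $\hat f(E)=0$ for all $f$, so $\mathfrak h(E)=0$.

If $\epsilon'=-\epsilon$, apply them to $\psi_f^{\epsilon}$. This gives $\langle\psi_f^\epsilon,J_j\psi_f^\epsilon\rangle\to2\pi\epsilon\|\hat f(E)\|^2$. Since $J_j(E)=J_0(E)$, (4) yields
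$$4\pi^2\langle\hat f,J_0(E)\hat f\rangle=\lim_j\langle\psi_f^+-\psi_f^-,J_j(\psi_f^+-\psi_f^-)\rangle=2\pi\epsilon\|\hat f(E)\|^2 .$$

In both cases $J_0(E)=\frac{\epsilon}{2\pi}\mathrm{Id}$ on $\mathfrak h(E)$. Comparing with (5) and using Fubini's theorem, we find that almost surely
$$\dim\mathfrak h(E)=|\nu|,\qquad J_0(E)=\frac{\operatorname{sgn}\nu}{2\pi}\,\mathrm{Id}\qquad\text{for a.e. }E\in I.\tag{8}$$
Exhaust $\mathcal G$ by countably many intervals $I$. ∎

## 4. Absence of singular spectrum

**Proof of Theorem 1(b).** One random impurity suffices. Fix all $\omega_{jk}$ with $j\ne0$, and let $H$ be the operator without the impurity at $0$. Put $\lambda=\omega_{01}$, $y=(\omega_{0k})_{k\ge2}$, and
$$W=W(\lambda,y)=\lambda u_1+\sum_{k\ge2}y_ku_k,\qquad H_\omega=H+W .$$
As at the start of §3, for a.e. $y$ the coefficient of $H+W$ is massive. This property does not depend on $\lambda$, since $\operatorname{tr}(\sigma_3u_1)=0$.

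Call $E\in I$ *good* if the boundary value $F=F_0$ for $H$ exists and $\operatorname{Im}F\ne0$. Almost every $E$ is good. Indeed, (5) and $\nu\ne0$ give $Z\hat f\ne0$ for some $f\in\mathcal F$. Then $1_BZ\hat f\neq0$ by Lemma 5(i), and (4) applies.

**Claim.** *Let $E$ be good. For a.e. $y$, the operator $1+FW(\lambda,y)$ is invertible on $L^2(B)$ for every real $\lambda$.*

The operator $F$ is compact, $\operatorname{Im}F\ge0$, and $(H-E)Ff=(H-E)F^*f=f$ on $B$. For real $\lambda$ set
$$\mathcal S(W)=\{\phi\in L^2(B):(1+FW)\phi\in\operatorname{Ran}\operatorname{Im}F\}.$$
Every element of $\mathcal S(W)$ solves $(H+W-E)\phi=0$ on $B$. We need three facts.

**(A)** *$\mathcal S(W)$ strictly contains $\ker(1+FW)$.*

If $(1+WF^*)f=0$, then $\langle F^*f,f\rangle$ is real, so $(\operatorname{Im}F)f=0$. By the Fredholm alternative, $\operatorname{Ran}(1+FW)$ therefore contains the nonzero space $\operatorname{Ran}\operatorname{Im}F$.

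**(B)** *If $W'$ is Hermitian, $(1+FW')\psi'=0$ and $\phi\in\mathcal S(W)$, then $\langle\psi',(W'-W)\phi\rangle=0$.*

Put $f=W'\psi'$. Then $Ff=-\psi'$ and $\langle f,Ff\rangle$ is real. Hence $(\operatorname{Im}F)f=0$ and $F^*f=-\psi'$. So
$$0=\langle f,(1+FW)\phi\rangle=\langle\psi',W'\phi\rangle-\langle\psi',W\phi\rangle .$$

**(C)** *For each $y$, the values of $\lambda$ at which $1+FW$ is not invertible form a discrete set.* We call them roots.

At $\lambda=-i$, a kernel vector $\psi$ satisfies $0\le\operatorname{Im}\langle W\psi,FW\psi\rangle=-\langle\psi,u_1\psi\rangle$, so $\psi=0$. Now apply the analytic Fredholm theorem.

*Proof of the claim.* For a compact interval $\mathcal J$ with rational endpoints and an integer $d\ge1$, let $\mathcal B_{\mathcal J,d}$ be the set of $y$ that have exactly one root in $\mathcal J$, with kernel of dimension $d$. It is Borel, because each condition $\dim\ker\ge d$ is closed in $(F,\lambda,y)$. By (C), it suffices to show that each $\mathcal B_{\mathcal J,d}$ is null.

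Suppose that one is not. On each coordinate line, the isolated points of $\mathcal B_{\mathcal J,d}$ form a countable set, hence a null set. So we can choose $y\in\mathcal B_{\mathcal J,d}$ that gives a massive coefficient and is not isolated on any coordinate line.

Let $\lambda\in\mathcal J$ be its root, let $W=W(\lambda,y)$, and pick $0\ne\psi\in\ker(1+FW)$. By (A), $\dim\mathcal S(W)\ge2$. So there is $0\ne\phi\in\mathcal S(W)$ with $\langle\psi,u_1\phi\rangle=0$.

Fix $k\ge2$. Choose $0\ne\tau_i\to0$ with $y+\tau_ie_k\in\mathcal B_{\mathcal J,d}$, and let $\lambda_i\in\mathcal J$ be the corresponding roots. Every limit point of $(\lambda_i)$ is a root for $y$, so $\lambda_i\to\lambda$.

The kernels at these roots all have dimension $d$. Since $F$ is compact, orthonormal bases of them converge, along a subsequence, to an orthonormal basis of $\ker(1+FW)$. So they contain vectors $\psi_i\to\psi$. Put $c_i=(\lambda_i-\lambda)/\tau_i$. By (B),
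$$\langle\psi_i,(u_k+c_iu_1)\psi\rangle=0,\qquad\langle\psi_i,(u_k+c_iu_1)\phi\rangle=0 .$$
Since $\langle\psi,u_1\psi\rangle>0$, the first identity shows that $c_i$ converges. The second then gives $\langle\psi,u_k\phi\rangle=0$. This holds for every $k$, which contradicts Lemma 5(ii). The claim is proved.

*End of the proof.* Let $\Sigma_y$ be the set of $E\in I$ that are not good or that admit a real root. By the claim and Fubini's theorem, $\Sigma_y$ is Lebesgue-null for a.e. $y$. It does not depend on $\lambda$.

For $E\in I\setminus\Sigma_y$ and any real $\lambda$, with $F(z)=1_BR(z)1_B$, the operator
$$1_B(H+W-z)^{-1}1_B=(1+F(z)W)^{-1}F(z)$$
stays bounded as $z\to E+i0$. By de la Vallée Poussin's theorem, for $f\in L^2(B)$ the singular part in $I$ of the spectral measure of $f$ is carried by $\Sigma_y$.

We now use spectral averaging [CH]: if $H'$ is self-adjoint, $u\ge0$ is bounded and $\Sigma$ is Lebesgue-null, then $u^{1/2}1_\Sigma(H'+\lambda u)=0$ for a.e. $\lambda$. With $u=u_1$, this gives $1_B1_{\Sigma_y}(H+W)=0$ for a.e. $\lambda$.

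So, almost surely, every $f\in L^2(B)$ has an absolutely continuous spectral measure in $I$. If $A\subset I$ is a null set carrying the singular spectrum, then $1_BP_A=0$. Lemma 5(iii) gives $P_A=0$. ∎

## 5. Averaging along the wall

From now on $\nu>0$. Let $\mathcal X$ be the set of all walls $b=(\Phi,Q)$ with the given constants. Give it locally uniform convergence in $\Phi$ and weak-* convergence in $Q$. It is compact and metrizable, by Arzelà–Ascoli, Banach–Alaoglu and the convexity of (1). The space $\Omega=[-1,1]^{\mathbb Z\times\mathbb N}$ is compact too, and $(b,\omega)\mapsto Q_\omega$ is weak-* continuous.

Call $(b,\omega)$ **regular** if $H_\omega$ has no singular spectrum in $\mathcal G$ and satisfies (8). We have proved that, for *every* $b\in\mathcal X$, the pair $(b,\omega)$ is regular for a.e. $\omega$.

**Lemma 8.** *For $g\in C_c^\infty(\mathcal G)$ real and $T=\chi_0$ or $J_0$, the operator $g(H)Tg(H)$ depends continuously on the wall in trace norm. For an interval $A\subset I$, the operator $P_ATP_A$ is trace-norm continuous in $(b,\omega)$ at each regular point.*

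*Proof.* Let the walls converge, with operators $H_i$ and limit $H$. For nonreal $z$, the functions $(H_i-z)^{-1}f$ are bounded in $H^1$. By Rellich's theorem, each weak limit point solves $(H-z)\phi=f$. So the resolvents converge weakly for all nonreal $z$, and hence strongly.

By Lemma 3(i), $\mathcal E_{H_i}(x)^*$ is approximated, uniformly in $i$, by $g(H_i)$ applied to a mollified point mass at $x$. Hence $\mathcal E_{H_i}(x)\to\mathcal E_H(x)$ in norm.

Now write
$$g(H)Tg(H)=\int\mathcal E_H(x)^*T(x)\mathcal E_H(x)\,dx$$
as an integral in the trace class. The functions $T_i$ converge weak-* to $T$. On their supports $|x|\le K(1+|r|)$, so the tails of the integrals are uniformly small by Lemma 3(iii). This proves the first statement.

The second follows because $P_A$ converges strongly when the endpoints of $A$ are not eigenvalues of the limit. ∎

For a function $h$ on $\mathcal X\times\Omega$, let $h^{(j)}$ be its value after recentring at $x_j$. That is, $h^{(j)}$ is the value of $h$ at
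$$\big(\Phi(x_j+\cdot)-(j,0),\ Q(x_j+\cdot),\ (\omega_{j+i,k})_{i,k}\big).$$

**Lemma 9.** *Let $h$ be real, bounded, and continuous at every regular point. Then $b\mapsto\mathbb Eh(b,\cdot)$ is continuous. For every $b$, almost surely,*
$$\frac1L\sum_{0\le\pm j<L}\big(h^{(j)}-\mathbb Eh^{(j)}\big)\to0 .$$

*Proof.* Continuity follows from dominated convergence.

If $h$ is continuous everywhere, it is a uniform limit of functions that involve only finitely many impurities. For such functions, $h^{(j)}$ is a bounded sequence with finite range of dependence, and the strong law of large numbers applies.

In general, let $h_p^-\le h\le h_p^+$ be the lower and upper $p$-Lipschitz envelopes of $h$. Their difference decreases to $0$ at each regular point as $p\to\infty$. By Dini's theorem, $\mathbb E(h_p^+-h_p^-)\to0$ uniformly on $\mathcal X$. Apply the continuous case to $h_p^\pm$. ∎

Divide $I$ into $2^n$ equal intervals $I_\alpha$, with spectral projections $P_\alpha$. Define
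$$\beta_n=\sum_\alpha\operatorname{Tr}(P_\alpha J_0P_\alpha)_-,\qquad\delta_n=\sum_\alpha\ \min_{1/K\le\theta\le n}\|P_\alpha(\chi_0-\theta J_0)P_\alpha\|_1,$$
where $T_-$ denotes the negative part of $T$. The first quantity measures backflow. The second measures how far the density is from being proportional to the current.

**Lemma 10.** *We have $\sup_b\mathbb E\beta_n\to0$. If $\nu=1$, then also $\sup_b\mathbb E\delta_n\to0$.*

*Proof.* For mutually orthogonal projections, $\sum_i\|P_iTP_i\|_1\le\|T\|_1$. Also $2\operatorname{Tr}T_-=\|T\|_1-\operatorname{Tr}T$. So both sequences are uniformly bounded and decrease in $n$.

By Lemmas 8 and 9, their expectations are continuous on $\mathcal X$. By Dini's theorem, it suffices to prove convergence to $0$ at each regular point.

At such a point, identify $\operatorname{Ran}P_I$ with $L^2(I;\mathbb C^\nu)$. A trace class operator $T=\sum|a_i\rangle\langle b_i|$ has a diagonal $T(E)=\sum a_i(E)b_i(E)^*$, with $\int\|T(E)\|_1dE\le\|T\|_1$. For $P_IJ_jP_I$ this diagonal is the matrix $J_j(E)$ of §2.4. We have
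$$\lim_{n\to\infty}\sum_\alpha\|P_\alpha TP_\alpha\|_1=\int_I\|T(E)\|_1\,dE.\tag{9}$$
Indeed, if the sum defining $T$ is finite and the $a_i,b_i$ are dyadic step functions, equality holds for large $n$. Such $T$ are dense, and both expressions are seminorms bounded by $\|T\|_1$.

By (8), $J_0(E)\ge0$, so (9) gives $\beta_n\to0$.

If $\nu=1$, the diagonal of $P_I\chi_0P_I$ is $\rho_0/2\pi$. The inequality $J_0\le K\chi_0$ and (8) give $\rho_0\ge1/K$, and (2) bounds $\int_I\rho_0$ uniformly. Let $\theta\ge1/K$ be a dyadic step function. Applying (9) to $P_I\chi_0P_I-\theta(H_\omega)P_IJ_0P_I$ gives
$$\lim_n\delta_n\le\frac1{2\pi}\|\rho_0-\theta\|_{L^1(I)},$$
which can be made arbitrarily small. ∎

Let $\varepsilon_n\to0$ bound the suprema in Lemma 10. By Lemma 9, for the given wall, almost surely and for all $n$,
$$\limsup_{L\to\infty}\frac1L\sum_{|j|\le L}\beta_n^{(j)}\le2\varepsilon_n,\qquad\text{and likewise for }\delta_n\text{ if }\nu=1.\tag{10}$$

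## 6. The dynamics

Fix a regular $\omega$ for which (10) holds. Require also that the conclusion of Lemma 9 hold for each $h=\operatorname{Tr}(P_\alpha\chi_0P_\alpha)$. We impose this for countably many intervals $I$ exhausting $\mathcal G$; the resulting event has probability one.

By density and scaling, it suffices to treat $\psi\in\operatorname{Ran}P_I$ with $|\hat\psi(E)|\le1$. Put $\psi^\alpha=P_\alpha\psi$. We use two facts.

First, for a trace class operator $T$ on $\operatorname{Ran}P_I$, Plancherel's theorem applied to each rank-one term gives
$$\int_{\mathbb R}|\langle\psi_t,T\psi_t\rangle|\,dt\le2\pi\|T\|_1,\qquad\int_{\mathbb R}\langle\psi_t,T\psi_t\rangle\,dt=2\pi\int_I\langle\hat\psi,T(E)\hat\psi\rangle\,dE.\tag{11}$$

Second, for bounded Lipschitz $\varphi$ and fixed $n$,
$$\langle\psi_t,\varphi(s/t)\psi_t\rangle-\sum_\alpha\langle\psi_t^\alpha,\varphi(s/t)\psi_t^\alpha\rangle\to0.\tag{12}$$
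To see this, approximate $\psi^\alpha$ by $g(H_\omega)\psi^\alpha$, with $g$ smooth and supported in the interior of $I_\alpha$. Then $g(H_\omega)\psi^{\alpha'}=0$ for $\alpha'\ne\alpha$, while $\|[g(H_\omega),\varphi(s/t)]\|=O(1/t)$.

### Proof of Theorem 1(c)

Confinement was proved in §2.1. For the motion along the wall, put
$$p_j(t)=\sum_\alpha\langle\psi_t^\alpha,(1-\Lambda_j)\psi_t^\alpha\rangle,\qquad\text{so that}\qquad p_j'(t)=-\sum_\alpha\langle\psi_t^\alpha,J_j\psi_t^\alpha\rangle .$$
By (11) and (8), $\int_{\mathbb R}p_0'=-\|\psi\|^2$. Since $0\le p_0\le\|\psi\|^2$, it follows that $p_0(t)\to0$ as $t\to+\infty$.

For $j\ge0$ we have $0\le\Lambda_0-\Lambda_j\le\sum_{i=0}^j\chi_i$. So (2) and (11) give
$$\int_{\mathbb R}(p_j-p_0)\,dt\le C(j+1),$$
with $C$ independent of $n$. Applying (11) to the negative parts of $P_\alpha J_jP_\alpha$ gives
$$p_j(t)\le p_j(t')+2\pi\beta_n^{(j)}\qquad(t'\le t).$$
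Averaging over $t'\in[0,t]$, we obtain
$$p_j(t)\le\frac1t\int_0^tp_0+\frac{C(j+1)}t+2\pi\beta_n^{(j)}.\tag{13}$$

Choose a Lipschitz $\varphi$ with $1_{(-\infty,v]}\le\varphi\le1_{(-\infty,2v]}$. For $j\ge2vt$ we have $\varphi(s/t)\le1-\Lambda_j$. Average (13) over $2vt\le j\le3vt$, and use (10) and (12):
$$\limsup_{t\to\infty}\|1_{\{s\le vt\}}\psi_t\|^2\le3Cv+12\pi\varepsilon_n .$$
Let $n\to\infty$ and then $v\to0$. ∎

### Proof of Theorem 2

Fix $n$. Let $\theta_{j\alpha}\in[1/K,n]$ be minimizers in the definition of $\delta_n^{(j)}$, and put
$$\Theta_\alpha(a)=\int_0^a\theta_{\lfloor a'\rfloor,\alpha}\,da' .$$
Its inverse $\ell_\alpha$ is $K$-Lipschitz.

*Step 1: $\psi_t^\alpha$ is located near $s=\ell_\alpha(t)$.* Fix $0<\eta<1$ and $\zeta\in C_c^\infty(-\eta,\eta)$ with $0\le\zeta\le1=\zeta(0)$. For $0\le t'\le t$, let
$$m_\alpha(t')=\Big\langle\psi_{t'}^\alpha,\ \zeta\Big(\frac{\Theta_\alpha(s)-t'}t\Big)\psi_{t'}^\alpha\Big\rangle .$$
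Then $m_\alpha(0)\to\|\psi^\alpha\|^2$ as $t\to\infty$. Differentiating, and freezing $\zeta'$ on each strip $j\le s<j+1$, we find
$$m_\alpha'(t')=\frac1t\sum_j\zeta'\Big(\frac{\Theta_\alpha(j)-t'}t\Big)\big\langle\psi_{t'}^\alpha,(\theta_{j\alpha}J_j-\chi_j)\psi_{t'}^\alpha\big\rangle+O_{n,\eta}(t^{-2}).$$
Only $|j|\le2Kt$ contribute. By (11),
$$\sum_\alpha|m_\alpha(t)-m_\alpha(0)|\le\frac{C_\eta}t\sum_{|j|\le2Kt}\delta_n^{(j)}+o(1),$$
with $C_\eta$ independent of $n$.

Wherever $\zeta((\Theta_\alpha(s)-t)/t)\neq0$, we have $|s-\ell_\alpha(t)|\le K\eta t$. Together with (10) and (12), this gives
$$\limsup_{t\to\infty}\Big|\langle\psi_t,\varphi(s/t)\psi_t\rangle-\sum_\alpha\varphi\big(\ell_\alpha(t)/t\big)\|\psi^\alpha\|^2\Big|\le C\eta+C_\eta\varepsilon_n.\tag{14}$$

*Step 2: $\ell_\alpha$ is close to $\ell$.* Let $\alpha(E)$ be the index with $E\in I_{\alpha(E)}$, and put $\theta_j(E)=\theta_{j,\alpha(E)}$. Let $\mathcal A$ be the operator that averages a function over each $I_\alpha$. Taking diagonals in the definition of $\delta_n^{(j)}$ gives
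$$\|\rho_j-\theta_j\|_{L^1(I)}\le2\pi\delta_n^{(j)} .$$
Since $\mathcal A$ is an $L^1$ contraction that fixes $\theta_j$, it follows that
$$\|\theta_j-\mathcal A\rho_j\|_{L^1(I)}\le2\pi\delta_n^{(j)},\qquad\|\mathcal A\,\mathbb E\rho_j-\mathbb E\rho_j\|_{L^1(I)}\le4\pi\varepsilon_n .$$
By Lemma 9, $\sum_{0\le j<L}(\mathcal A\rho_j-\mathcal A\,\mathbb E\rho_j)=o(L)$, uniformly on $I$. Adding these three estimates and using (10),
$$\limsup_{t\to\infty}\frac1t\int_I\ \sup_{0\le a\le Kt}|\Theta_{\alpha(E)}(a)-\mathcal T(a,E)|\,dE\le C\varepsilon_n .$$

The point $a=\ell(t,E)$ lies in $[0,Kt]$ and satisfies
$$|\ell_\alpha(t)-\ell(t,E)|\le K|\mathcal T(a,E)-\Theta_\alpha(a)| .$$
Since $\varphi$ is Lipschitz and $|\hat\psi|\le1$, we conclude that
$$\limsup_{t\to\infty}\Big|\sum_\alpha\varphi\big(\ell_\alpha(t)/t\big)\|\psi^\alpha\|^2-\int_I\varphi\big(\ell(t,E)/t\big)|\hat\psi(E)|^2dE\Big|\le C\varepsilon_n .$$
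Combine this with (14), let $n\to\infty$, and then let $\eta\to0$. ∎

## References

[AHS] S. Agmon, I. Herbst, E. Skibsted, *Perturbation of embedded eigenvalues in the generalized N-body problem*, Comm. Math. Phys. 122 (1989).

[As] K. Asano, *Notes on Hilbert transforms of vector valued functions in the complex plane and their boundary values*, Proc. Japan Acad. 43 (1967).

[Ba1] G. Bal, *Semiclassical propagation along curved domain walls*, arXiv, June 2022.

[Ba2] G. Bal, *Topological protection of perturbed edge states*, Commun. Math. Sci. 17 (2019).

[BBD+] G. Bal, S. Becker, A. Drouot, C. Fermanian Kammerer, J. Lu, A. Watson, *Edge state dynamics along curved interfaces*, arXiv:2106.00729.

[BW] A. Bols, A. H. Werner, *Absolutely continuous edge spectrum of Hall insulators on the lattice*, Ann. Henri Poincaré 23 (2022).

[BY] S. Becker, M. Yang, *Don't mind the gap: absolutely continuous edge spectrum in a mobility gap*, arXiv:2609.25000.

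[CB] B. Chen, G. Bal, *Scattering theory of topologically protected edge transport* (2025).

[CH] J.-M. Combes, P. D. Hislop, *Localization for some continuous, random Hamiltonians in d-dimensions*, J. Funct. Anal. 124 (1994), §4.

[DP] S. De Bièvre, J. V. Pulé, *Propagating edge states for a magnetic Hamiltonian*, Math. Phys. Electron. J. 5 (1999).

[Dr1] A. Drouot, *Topological insulators in semiclassical regime*, arXiv:2206.08238.

[Dr2] A. Drouot, *Reflectionless edge states in Dirac models of topological insulators*, arXiv:2609.16949.

[DSZ] A. Drouot, J. Shapiro, X. Zhu, *Absolutely continuous spectrum for truncated topological insulators*, arXiv:2410.02157.

[FGW] J. Fröhlich, G. M. Graf, J. Walcher, *On the extended nature of edge states of quantum Hall Hamiltonians*, Ann. Henri Poincaré 1 (2000).

[FV] N. Frantz, É. Vacelet, *Edge state propagation near multiple and singular interfaces*, arXiv:2607.24069.

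[Gu] I. Guarneri, *Spectral properties of quantum diffusion on discrete lattices*, Europhys. Lett. 10 (1989).

[JL] V. Jakšić, Y. Last, *Spectral structure of Anderson type Hamiltonians*, Invent. Math. 141 (2000).

[Ko] S. Kotani, *Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schrödinger operators*, in Stochastic Analysis, North-Holland, 1984.

[LS] Y. Last, B. Simon, *Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schrödinger operators*, Invent. Math. 135 (1999).

[LSS] A. W. W. Ludwig, H. Schulz-Baldes, M. Stolz, *Lyapunov spectra for all symmetry classes of quasi-one-dimensional disordered systems of non-interacting Fermions*, arXiv:1212.0322.

[SS] C. Sadel, H. Schulz-Baldes, *Random Dirac operators with time-reversal symmetry*, arXiv:0902.1935.

[St] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton University Press, 1970.

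[Tu] P. Tukia, *Extension of quasisymmetric and Lipschitz embeddings of the real line into the plane*, Ann. Acad. Sci. Fenn. Ser. A I Math. 6 (1981).

[Va] É. Vacelet, *Propagation of semiclassical measures between two topological insulators*, arXiv:2412.11928.
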